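\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rank}}

\title{Congruency-Constrained Bipartite Matching is in $\NC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a modulus $m$. Does a given bipartite graph with red and blue edges have a perfect matching whose number of red edges is congruent to $r$ modulo $m$? A randomised parallel algorithm for this question has been known since 1987. We remove the randomness. For every fixed finite abelian group, the group-constrained problem reduces to a constant number of rounds of ordinary bipartite matching queries, and therefore lies in $\NC$. The reduction rests on an Erd\H{o}s--P\'osa type theorem for group-labelled digraphs: either every group element is the total label of a family of disjoint directed cycles, or a bounded set of vertices meets all directed cycles whose label lies outside some proper subgroup.
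\end{abstract}

\section{Introduction}

Whether a bipartite graph has a perfect matching can be decided in polynomial time and, by a recent theorem of Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT}, in $\NC$. Much less is understood once the matching has to satisfy an arithmetic condition. The \textsc{Exact Matching} problem of Papadimitriou and Yannakakis \cite{PY} asks for a perfect matching with exactly $r$ red edges. Mulmuley, Vazirani and Vazirani \cite{MVV} gave a randomised parallel algorithm for it, and its derandomisation has been a prominent problem ever since.

The natural relaxation prescribes the number of red edges only modulo a fixed integer. More generally, for a fixed finite abelian group $\Gamma$, we consider the following problem.

\begin{quote}
$\Gamma$-\textsc{Matching}. Given a bipartite graph $B$, a labelling $\gamma\colon E(B)\to\Gamma$ and an element $g\in\Gamma$, decide whether $B$ has a perfect matching $M$ with $\sum_{e\in M}\gamma(e)=g$.
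\end{quote}

We derandomise the parallel algorithm for this problem in three steps.
\begin{enumerate}
\item If some label is missing, the characters of $\Gamma$ are linearly dependent as functions on the perfect matchings.
\item Such a dependency forces all alternating cycles, after boundedly many matching edges are fixed, to have labels in a proper subgroup.
\item The instance then falls into pieces that are instances for this subgroup, and these can be solved simultaneously.
\end{enumerate}

\paragraph{Our contribution}
We show that, up to a constant number of parallel rounds, a fixed group constraint does not make bipartite matching harder.

\begin{theorem}\label{thm:reduction}
For every finite abelian group $\Gamma$, the problem $\Gamma$-\textsc{Matching} can be decided in a constant number of rounds, each consisting of a deterministic logarithmic-space computation and polynomially many simultaneous calls to an oracle that decides whether a bipartite graph has a perfect matching. If the oracle returns a perfect matching whenever one exists, then a perfect matching of label $g$ can be found in the same way.
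\end{theorem}

Combined with \cite{CGGRT}, this yields the result in the title.

\begin{corollary}\label{cor:NC}
For every finite abelian group $\Gamma$, the problem $\Gamma$-\textsc{Matching} lies in $\NC$.
\end{corollary}

The main work lies in the second step, which is a statement about digraphs. A \emph{packing} is a possibly empty family of pairwise vertex-disjoint directed cycles, and its label is the sum of the labels of its arcs.

\begin{theorem}\label{thm:structure}
There is a function $\kappa\colon\N\to\N$ with the following property. If the arcs of a digraph $D$ are labelled by a finite abelian group $\Gamma$, then
\begin{enumerate}
\item every element of $\Gamma$ is the label of a packing in $D$, or
\item there are a set $X\subseteq V(D)$ with $|X|\le\kappa(|\Gamma|)$ and a proper subgroup $H$ of $\Gamma$ such that every directed cycle of $D-X$ has its label in $H$.
\end{enumerate}
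\end{theorem}

For instance, let $p$ be a prime. Then either every residue modulo $p$ is the total length of some packing, or $\kappa(p)$ vertices meet all directed cycles whose length is not divisible by $p$. The disjoint union of $p-2$ cycles of length $p+1$ shows that $\kappa(p)\ge p-2$.

\subsection{Organisation}

The rest of this section fixes notation and reviews earlier work. Section~\ref{sec:background} relates perfect matchings to packings. In Section~\ref{sec:structure} we state a more general form of Theorem~\ref{thm:structure}, and in Section~\ref{sec:consequences} we deduce Theorem~\ref{thm:reduction}. Sections~\ref{sec:summary} to~\ref{sec:proof} prove the general statement.

\subsection{Preliminaries}

Graphs and digraphs are finite and have no loops or parallel edges, although a digraph may contain two opposite arcs. Paths, walks and cycles in digraphs are directed, and \emph{disjoint} means vertex-disjoint. We identify a packing with its set of arcs. The colour classes of a bipartite graph are called $V_1$ and $V_2$. We write $[m]$ for $\{1,\dots,m\}$, and $A[R,S]$ for the submatrix of $A$ with rows $R$ and columns $S$. The empty matrix has determinant $1$.

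Since closed walks decompose into cycles, we have the following standard fact.

\begin{observation}\label{obs:potential}
Let the arcs of a strongly connected digraph carry values $\theta(e)$ in an abelian group such that every cycle has total value zero. Then there is a function $\sigma$ on the vertices with $\theta(uv)=\sigma(v)-\sigma(u)$ for every arc $uv$.
\end{observation}

In Theorem~\ref{thm:reduction}, the computation in each round may read the input and all results of earlier rounds. Reachability in digraphs reduces in logarithmic space to bipartite perfect matching \cite{CSV}, so polynomially many reachability questions can be answered in one round.

\subsection{Exact Matching and its Modular Relaxation}

For $\Gamma=\Z_2$ a deterministic polynomial-time algorithm is known, even in general graphs \cite{ESW}. In the bipartite case it suffices to look for one alternating cycle that changes the parity. For $\Z_3$ this argument fails, because one may need two disjoint cycles, each of which is useless alone.

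N\"agele, Santiago and Zenklusen \cite{NSZ} and N\"agele, N\"obel, Santiago and Zenklusen \cite{NNSZ} met the same obstacle in their work on integer programs with bounded subdeterminants. Their algorithms are randomised because they solve congruency-constrained circulation problems through exact matching.

Goel \cite{Goel} recently obtained a deterministic subexponential algorithm for \textsc{Exact Matching} that also handles group labels. A preprint of Du \cite{Du} announces polynomial time for bipartite graphs. We have not verified that argument and do not use it. Apart from this announcement, we know of no published deterministic polynomial-time algorithm, let alone an $\NC$ algorithm, for $\Z_m$-\textsc{Matching} with $m\ge3$.

\subsection{Packing and Covering in Digraphs}

Reed, Robertson, Seymour and Thomas \cite{RRST} proved that a digraph has many disjoint cycles or a small set of vertices meeting all cycles. The analogous statement for odd cycles is false, and Kawarabayashi, Kreutzer, Kwon and Xie \cite{KKKX} proved a half-integral version. Half-integral packings do not correspond to matchings. Theorem~\ref{thm:structure} keeps the cycles disjoint, and asks for many total labels in place of many cycles.

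As in \cite{KKKX}, the absence of a small hitting set will lead to a haven and then to a wall.

\begin{definition}[Haven]
A \emph{haven of order $h$} in a digraph $D$ assigns to every $X\subseteq V(D)$ with $|X|<h$ a strong component $\beta(X)$ of $D-X$, such that $\beta(Y)\subseteq\beta(X)$ whenever $X\subseteq Y$ and $|Y|<h$.
\end{definition}

We need only the following properties of a \emph{cylindrical wall of order $w$}. It is the union of disjoint cycles $Q_1,\dots,Q_w$ and of $2w$ disjoint \emph{horizontal paths}, each of which meets each $Q_i$ in a non-empty path. Half of the horizontal paths are \emph{rightward}: they start on $Q_1$, meet $Q_1,\dots,Q_w$ in this order and end on $Q_w$. The others are \emph{leftward} and do the same in the reverse order.

\begin{theorem}[Directed Grid Theorem \cite{KK}]\label{thm:grid}
There is a function $h\colon\N\to\N$ with $h(w)\ge w$ such that the following holds. If $\beta$ is a haven of order $h(w)$ in $D$, then $D$ contains a cylindrical wall of order $w$ such that, for every $X\subseteq V(D)$ with $|X|<w$, one of the cycles $Q_i$ lies in $\beta(X)$.
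\end{theorem}

This is the form of the theorem in which the wall is controlled by the given obstruction. See \cite{GKKK22,KKKX} for the equivalent formulations with brambles and well-linked sets. A set $X$ with $|X|<w$ misses a rightward and a leftward path, so $\beta(X)$ in fact contains \emph{every} $Q_i$ that is disjoint from $X$.

Two techniques come from proofs of flat wall theorems. One is to cover the troublesome paths that leave a wall by small sets and then pass to slices avoiding these sets \cite{GKKK20,GW}. The other is to gain routing freedom by changing the perfect matching inside the wall, as Giannopoulou and Wiederrecht do in \cite{GW}.

\section{Matching Theoretic Background}\label{sec:background}

Let $B$ be a bipartite graph with a labelling $\gamma\colon E(B)\to\Gamma$. We write $\gamma(F)$ for the sum of the labels in a set $F$ of edges, and $\Lambda(B)$ for the set of labels of the perfect matchings of $B$.

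\begin{definition}[$M$-Direction]
Let $M$ be a perfect matching of $B$. The \emph{$M$-direction} of $B$ is the digraph with vertex set $M$ that has, for each edge $ab\notin M$ with $a\in V_1$ and $b\in V_2$, an arc from the edge $e\in M$ covering $a$ to the edge of $M$ covering $b$. This arc has label $\gamma(ab)-\gamma(e)$.
\end{definition}

The map $N\mapsto N\setminus M$ is a bijection from the perfect matchings of $B$ to the packings of the $M$-direction. The packing corresponding to $N$ has label $\gamma(N)-\gamma(M)$.

An edge is \emph{admissible} if it lies in a perfect matching. The components of the subgraph formed by the admissible edges are the \emph{elementary components} of $B$. They correspond to the strong components of the $M$-direction. Hence they are induced subgraphs, and they can be ordered so that every edge joining two of them has its $V_1$-end in the earlier one. This is the Dulmage--Mendelsohn decomposition; see \cite{LP}.

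\begin{lemma}\label{lem:pi}
Let $H$ be a subgroup of $\Gamma$ that contains the label of every cycle of the $M$-direction of $B$. Then there is $\pi\colon V(B)\to\Gamma$ with $\gamma(ab)-\pi(a)-\pi(b)\in H$ for every admissible edge $ab$.
\end{lemma}

\begin{proof}
Apply Observation~\ref{obs:potential} over $\Gamma/H$ to each strong component, and lift the resulting function to $\sigma\colon M\to\Gamma$. For $e=ab\in M$ with $a\in V_1$, put $\pi(a)=\gamma(e)-\sigma(e)$ and $\pi(b)=\sigma(e)$.
\end{proof}

\section{The Structure Theorem}\label{sec:structure}

For the induction it is convenient to replace the characters of $\Gamma$ by arbitrary multiplicative weights.

\begin{definition}[Dependent Weightings]
A \emph{weighting} of a digraph $D$ is a map $\omega\colon E(D)\to\C\setminus\{0\}$. The weight of a set of arcs, or of a walk, is the product of the weights of its arcs, counted with multiplicity. Weightings $\omega_1,\dots,\omega_m$ are \emph{dependent} if there are $c_1,\dots,c_m\in\C$, not all zero, such that
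\begin{equation}\label{eq:relation}
\sum_{i=1}^m c_i\,\omega_i(N)=0\qquad\text{for every packing $N$ in $D$.}
\end{equation}
Otherwise they are \emph{independent}.
\end{definition}

\begin{definition}[Separating Cycle]
A cycle $C$ \emph{separates} $i$ and $j$ if $\omega_i(C)\ne\omega_j(C)$. It is \emph{separating} if it separates some pair. For $D'\subseteq D$, let $\tau_{ij}(D')$ be the least number of vertices meeting all cycles of $D'$ that separate $i$ and $j$. The \emph{classes of $D'$} are the classes of the equivalence relation on $[m]$ given by $\tau_{ij}(D')=0$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a non-decreasing function $\kappa\colon\N\to\N$ such that, if $\omega_1,\dots,\omega_m$ are dependent weightings of a digraph $D$, then $\tau_{ij}(D)\le\kappa(m)$ for some $i\ne j$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\gamma$ be the labelling, and suppose that no packing has label $g$. By orthogonality of characters,
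\[
\sum_\chi\chi(-g)\,\chi(\gamma(N))=0
\]
for every packing $N$, where $\chi$ runs over the $|\Gamma|$ complex characters of $\Gamma$. So the weightings $\chi\circ\gamma$ are dependent. Theorem~\ref{thm:main} gives characters $\chi\ne\chi'$ and a set $X$ of at most $\kappa(|\Gamma|)$ vertices such that $\chi$ and $\chi'$ agree on the label of every cycle of $D-X$. Let $H$ be the kernel of $\chi/\chi'$.
\end{proof}

\section{Consequences for Bipartite Matching}\label{sec:consequences}

Fix a non-trivial finite abelian group $\Gamma$ and put $k=\kappa(|\Gamma|)+1$.

\begin{definition}[Reducing Pair]
A \emph{reducing pair} for $B$ consists of a matching $F$ with $|F|\le k$ and a proper subgroup $H$ of $\Gamma$ such that $B-V(F)$ has a perfect matching, and there is a map $\pi\colon V(B)\setminus V(F)\to\Gamma$ with $\gamma(ab)-\pi(a)-\pi(b)\in H$ for every admissible edge $ab$ of $B-V(F)$.
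\end{definition}

Suppose that $B$ has a perfect matching $M$ and that $\Lambda(B)\ne\Gamma$. Theorem~\ref{thm:structure}, applied to the $M$-direction, and Lemma~\ref{lem:pi} give a reducing pair with $F\subseteq M$ and $|F|\le k-1$. It remains to compute $\Lambda(B)$ from a reducing pair. For this we use a simple case of the dynamic programming of Johnson, Robertson, Seymour and Thomas \cite{JRST}.

Let $(F,H)$ be a reducing pair. Let $B_1,\dots,B_r$ be the elementary components of $B-V(F)$, ordered as in Section~\ref{sec:background}, and let $B_0$ be the subgraph induced by $V(F)$. For $-1\le t\le r$ put $U_t=V(B_0)\cup\dots\cup V(B_t)$, so that $U_{-1}=\emptyset$. Let $\partial_t$ be the set of edges with exactly one end in $U_t$.

\begin{lemma}\label{lem:thin}
Every perfect matching $N$ of $B$ satisfies $|N\cap\partial_t|\le4k$ for all $t$.
\end{lemma}

\begin{proof}
The set $P=U_t\setminus V(F)$ contains equally many vertices of both colours. So $N$ has as many edges leaving $P$ from a vertex of $V_1$ as from a vertex of $V_2$. By the choice of the order, an edge of the second kind ends in $V(F)\cap V_1$. Thus at most $2k$ edges of $N$ leave $P$, and at most $2k$ edges of $N$ meet $V(F)$.
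\end{proof}

\begin{definition}[State Digraph]
The vertices of the \emph{state digraph} are the triples $(t,S,x)$ with $-1\le t\le r$, $S\subseteq\partial_t$, $|S|\le4k$ and $x\in\Gamma$. There is an arc from $(t-1,S,x)$ to $(t,S',x')$ if $S$ and $S'$ agree on $\partial_{t-1}\cap\partial_t$, the set $S\cup S'$ is a matching, and
\[
x'-x-\gamma(S'\setminus S)\in\Lambda\bigl(B_t-V(S\cup S')\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:state}
We have $g\in\Lambda(B)$ if and only if the state digraph has a path from $(-1,\emptyset,0)$ to $(r,\emptyset,g)$.
\end{lemma}

\begin{proof}
Let $N$ be a perfect matching of label $g$. Put $S_t=N\cap\partial_t$, and let $x_t$ be the total label of the edges of $N$ with an end in $U_t$. By Lemma~\ref{lem:thin} the triples $(t,S_t,x_t)$ are vertices of the state digraph, and they form the required path.

Conversely, consider a path with second coordinates $S_{-1},\dots,S_r$. By the agreement condition, an edge between $B_s$ and $B_t$ with $s<t$ lies either in all of $S_s,\dots,S_{t-1}$ or in none of the sets. Hence the edges of $\bigcup_j S_j$ that meet $B_t$ all belong to the matching $S_{t-1}\cup S_t$. For each $t$, add a perfect matching of $B_t-V(S_{t-1}\cup S_t)$ with the label required by the corresponding arc. The result is a perfect matching of $B$. Each of its edges has been counted once, so its label is $g$.
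\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We compute $\Lambda(B)$ by induction on $|\Gamma|$. One oracle call settles the case of the trivial group and the case that $B$ has no perfect matching. Otherwise we proceed as follows.

For all matchings $F$ with $|F|\le k$ simultaneously, we ask whether $B-V(F)$ has a perfect matching and which of its edges are admissible. Reachability queries then give its elementary components and a suitable order on them: sort the components by their number of ancestors.

For each proper subgroup $H$, form the graph on $(V(B)\setminus V(F))\times(\Gamma/H)$ that joins $(a,x)$ to $(b,\gamma(ab)-x)$ for every admissible edge $ab$ and every $x$. Fix a root $v_0$ in each elementary component. The pair $(F,H)$ is reducing exactly when, for each vertex $v$ of each component, only one vertex $(v,x)$ is connected to $(v_0,0)$. In that case we choose $\pi(v)$ in the coset $x$. So further reachability queries find a reducing pair and its map $\pi$, if there is one. If there is none, then $\Lambda(B)=\Gamma$.

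Otherwise we construct the state digraph of the first reducing pair $(F,H)$. It has polynomial size. The graph $B_0$ has bounded size and is handled by brute force. For $t\ge1$, the labelling $\gamma'(ab)=\gamma(ab)-\pi(a)-\pi(b)$ maps all edges of $B_t$ into $H$. On the perfect matchings of $B_t-Z$, for any vertex set $Z$, the labellings $\gamma$ and $\gamma'$ differ by the constant $\sum_{v\in V(B_t)\setminus Z}\pi(v)$. Hence all arcs of the state digraph are determined by polynomially many instances of $H$-\textsc{Matching}. By induction these can be solved simultaneously in a constant number of rounds. By Lemma~\ref{lem:state}, one more round yields $\Lambda(B)$.

Now suppose that the oracle returns matchings and that $g\in\Lambda(B)$. Obtain a perfect matching $M$, and let $B^i$ consist of $M$ and the first $i$ other edges. Solving all these instances simultaneously, find the least $i$ with $g\in\Lambda(B^i)$. If $i=0$, return $M$. Otherwise $\Lambda(B^{i-1})\ne\Gamma$, so Theorem~\ref{thm:structure} gives a set of at most $k-1$ edges of $M$ for $B^{i-1}$. Adding an edge of $M$ that meets the $i$th new edge, we see that $B^i$ has a reducing pair. Its state digraph is acyclic, so the answers to all reachability queries let us trace a path as in Lemma~\ref{lem:state} in logarithmic space. The matchings required by the arcs of this path are found simultaneously by induction.
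\end{proof}

\section{A Brief Summary of the Proof}\label{sec:summary}

We prove Theorem~\ref{thm:main} by induction on $m$. A single weighting is independent, because the empty packing has weight $1$, so we may put $\kappa(1)=0$. From now on let $m\ge2$, assume the theorem for fewer than $m$ weightings, and write $\kappa'=\kappa(m-1)$. Suppose that \eqref{eq:relation} holds although every $\tau_{ij}(D)$ is large.
\begin{enumerate}
\item The separating cycles cannot be spread over two disjoint parts of $D$. They therefore define a haven, and the haven controls a wall (Section~\ref{sec:haven}).
\item A wide slice of this wall can close any small family of disjoint paths that leave and re-enter it into a packing. It can also cancel the terms of \eqref{eq:relation} that it separates from a given term (Section~\ref{sec:wall}).
\item What remains of \eqref{eq:relation} is a linear relation between the minors of certain walk matrices. Two of these matrices must then differ by a matrix of small rank. This yields a small set of vertices meeting all walks on which the two weightings disagree (Section~\ref{sec:algebra}).
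\end{enumerate}
In Section~\ref{sec:proof} we combine the sets obtained from three slices and contradict the definition of the haven.

\section{Step 1: Locate the Separating Cycles}\label{sec:haven}

\begin{lemma}\label{lem:split}
Let $D_1$ and $D_2$ be disjoint subdigraphs of $D$, each containing a separating cycle. If $\tau_{ij}(D_1)+\tau_{ij}(D_2)>m\kappa'$ for all $i\ne j$, then $\omega_1,\dots,\omega_m$ are independent.
\end{lemma}

\begin{proof}
Assume \eqref{eq:relation}. We show that all $c_i$ vanish.

Suppose first that one of the two subdigraphs, say $D_a$, has $\tau_{ij}(D_a)>\kappa'$ for all $i\ne j$. Let $C$ be a separating cycle of the other. For every packing $N$ in $D_a$ and every $l\in[m]$, applying \eqref{eq:relation} to $N\cup C$ and to $N$ gives
\[
\sum_{i\ne l}c_i\bigl(\omega_i(C)-\omega_l(C)\bigr)\,\omega_i(N)=0.
\]
By induction all these coefficients vanish. For each $i$ there is an $l$ with $\omega_l(C)\ne\omega_i(C)$, so $c_i=0$.

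In general, start with $D_1'=D_1$. While some pair has $0<\tau_{ij}(D_1')\le\kappa'$, delete from $D_1'$ at most $\kappa'$ vertices meeting all cycles that separate this pair. Each deletion lowers the number of classes, so there are at most $m-1$ deletions. At the end, indices in different classes of $D_1'$ satisfy $\tau_{ij}(D_1')>\kappa'$. Distinct indices in the same class satisfy $\tau_{ij}(D_1)\le(m-1)\kappa'$, and hence $\tau_{ij}(D_2)>\kappa'$.

If $D_1'$ has one class or $m$ classes, the first case applies. Otherwise, for packings $N_1$ in $D_1'$ and $N_2$ in $D_2$,
\[
\sum_{\mathcal C}\Bigl(\sum_{i\in\mathcal C}c_i\,\omega_i(N_2)\Bigr)\omega_{\mathcal C}(N_1)=0,
\]
where $\mathcal C$ runs over the classes and $\omega_{\mathcal C}$ is any weighting in $\mathcal C$. There are fewer than $m$ classes, so induction in $D_1'$ shows that each inner sum vanishes for all $N_2$. Each class has fewer than $m$ members, so induction in $D_2$ shows that all $c_i$ vanish.
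\end{proof}

\begin{lemma}\label{lem:haven}
Suppose that $\omega_1,\dots,\omega_m$ are dependent and that $\tau_{ij}(D)>m\kappa'+h$ for all $i\ne j$. Then $D$ has a haven $\beta$ of order $h$ such that every $\beta(X)$ contains, for all $i\ne j$, a cycle separating $i$ and $j$.
\end{lemma}

\begin{proof}
Let $|X|<h$. Then $\tau_{ij}(D-X)>m\kappa'$, and $\tau_{ij}(D-X)$ is the sum of the values of $\tau_{ij}$ on the strong components of $D-X$. If two of these components contained separating cycles, Lemma~\ref{lem:split} would apply to one of them and the union of all the others. So exactly one component $\beta(X)$ contains separating cycles, and it does so for every pair. If $X\subseteq Y$ and $|Y|<h$, then the component of $D-X$ containing $\beta(Y)$ has a separating cycle, so it is $\beta(X)$.
\end{proof}

\section{Step 2: Routing and Switching in a Wall}\label{sec:wall}

Let $W\subseteq D$ be a cylindrical wall of order $w\ge2m$.

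\begin{definition}[Slice]
For $a<b$, the \emph{slice} between $Q_a$ and $Q_b$ is the union of $Q_a,\dots,Q_b$ and, for every horizontal path, its shortest subpath containing all its vertices on these cycles. Its \emph{width} is $b-a+1$. A slice is \emph{divided} into slices $U_1,\dots,U_t$ if their index ranges partition its index range and appear in this order.
\end{definition}

Every slice is strongly connected and contains a subpath of each of the $2w$ horizontal paths.

\begin{definition}[State and Filling]
A \emph{state} is a pair $(I,J)$ of sets of horizontal paths with $|I|=|J|\le m$. In a slice $U$, its \emph{entries} are the first vertices in $U$ of the paths in $I$, and its \emph{exits} are the last vertices in $U$ of the paths in $J$. An \emph{$(I,J)$-filling} of $U$ is the arc set of a disjoint union, inside $U$, of $|I|$ paths from the entries to the exits and any number of cycles.
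\end{definition}

We do not prescribe which entry is joined to which exit.

\begin{lemma}\label{lem:route}
A slice of width at least $m$ has an $(I,J)$-filling for every state $(I,J)$.
\end{lemma}

\begin{proof}
A set of fewer than $|I|$ vertices misses a path in $I$, a path in $J$ and one of the cycles $Q_i$ of the slice. The union of these three contains a path within the slice from an entry to an exit. The claim follows from Menger's Theorem.
\end{proof}

Write $I^{\to}$ and $I^{\gets}$ for the sets of rightward and leftward paths in $I$, and similarly for $J$. The \emph{flux} of the state $(I,J)$ is
\[
\varphi=|I^{\to}|-|J^{\gets}|=|J^{\to}|-|I^{\gets}|,
\]
so $|\varphi|\le m$. A \emph{carrier} is a set $\mathcal P$ of $|\varphi|$ horizontal paths, rightward if $\varphi\ge0$ and leftward otherwise.

\begin{observation}\label{obs:concat}
Let $U$ be divided into $U_1,\dots,U_t$ with $t\ge2$, and let $\mathcal P$ be a carrier for the state $(I,J)$. There are states $(I_u,J_u)$ for $u\in[t]$, with $I_u=J_u=\mathcal P$ for $1<u<t$, such that the following holds. Any choice of $(I_u,J_u)$-fillings of the slices $U_u$, together with the segments of $\mathcal P$ between consecutive slices, forms an $(I,J)$-filling of $U$.
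\end{observation}

Indeed, for $\varphi\ge0$ the first and last states are $(I^{\to},J^{\gets}\cup\mathcal P)$ and $(I^{\gets}\cup\mathcal P,J^{\to})$. For $\varphi<0$ they are $(I^{\to}\cup\mathcal P,J^{\gets})$ and $(I^{\gets},J^{\to}\cup\mathcal P)$.

The next lemma shows that a separating cycle remains useful even when the paths of a filling have to cross it.

\begin{lemma}\label{lem:switch}
Let $U$ be divided into slices $U_1,U_2,U_3$ of width at least $m$, and let $C\subseteq U_2$ be a cycle separating $i$ and $j$. For every state $(I,J)$ there are $(I,J)$-fillings $F$ and $F'$ of $U$ with
\[
\omega_i(F')/\omega_i(F)\ne\omega_j(F')/\omega_j(F).
\]
\end{lemma}

\begin{proof}
Since $w\ge2m$, there are two disjoint carriers $\mathcal P_1$ and $\mathcal P_2$. By Lemma~\ref{lem:route} and Observation~\ref{obs:concat} there are $(I,J)$-fillings $F_1$ and $F_2$ of $U$ that meet $U_2$ exactly in the paths of $\mathcal P_1$ and of $\mathcal P_2$, respectively. Thus every vertex lies in at most two of $F_1$, $F_2$ and $C$.

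Form a bipartite graph with a vertex $v^+$ for each $v\in V(U)$ that is not an exit and a vertex $v^-$ for each $v\in V(U)$ that is not an entry. Add an edge $u^+v^-$ for each arc $uv$ of $U$, and an edge $v^+v^-$ whenever both ends exist. The perfect matchings of this graph correspond to the $(I,J)$-fillings.

Take the edges of $F_1$, $F_2$ and $C$ with multiplicity, and add copies of the edges $v^+v^-$ to obtain a $2$-regular bipartite multigraph. It splits into two perfect matchings. So there are fillings $F_3$ and $F_4$ with $F_3+F_4=F_1+F_2+C$ as multisets of arcs. For $\theta=\omega_i/\omega_j$ we get
\[
\theta(F_3)\,\theta(F_4)=\theta(F_1)\,\theta(F_2)\,\theta(C).
\]
As $\theta(C)\ne1$, the function $\theta$ is not constant on $F_1,\dots,F_4$.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
Let $L\ge2$ and $w=mL^m$. Then $W$ has a slice $W^*$ that is divided into $L$ slices of width at least $m$, each having the same classes as $W^*$.
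\end{lemma}

\begin{proof}
Start with $W$, and divide the current slice into $L$ slices of equal width. If one of them has fewer classes than the current slice, continue with it. This happens at most $m-1$ times, so the process stops at a slice of width at least $mL$. Every class of a slice is contained in a class of each of its subslices, so having equally many classes means having the same classes.
\end{proof}

\section{Step 3: From Minors to Hitting Sets}\label{sec:algebra}

\begin{definition}[Network and Walk Matrix]
A \emph{network} is a digraph with disjoint sets $S$ and $T$ of vertices, where those in $S$ have in-degree zero and those in $T$ have out-degree zero. For $S'\subseteq S$ and $T'\subseteq T$ with $|S'|=|T'|$, an \emph{$(S',T')$-flow} is the arc set of a disjoint union of $|S'|$ paths from $S'$ to $T'$ and any number of cycles.

Let $\F$ be the field of rational functions over $\C$ in variables $x_e$ for the arcs and $y_v$ for the vertices. For a weighting $\omega$, let $Z_\omega$ be the matrix with entry $y_v$ at $(v,v)$, entry $-\omega(e)x_e$ at $(u,v)$ for each arc $e=uv$, and zeros elsewhere. This matrix is invertible over $\F$. We put $G_\omega=Z_\omega^{-1}$ and call $K_\omega=G_\omega[S,T]$ the \emph{walk matrix} of $\omega$.
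\end{definition}

\begin{lemma}\label{lem:expand}
For all $S'\subseteq S$ and $T'\subseteq T$ of equal size,
\[
\det Z_\omega\cdot\det K_\omega[S',T']=\sum_O\mu_O\,\omega(O),
\]
where $O$ runs over the $(S',T')$-flows and each $\mu_O$ is a signed monomial that does not depend on $\omega$.
\end{lemma}

\begin{proof}
By Jacobi's formula for the minors of an inverse, the left side is the determinant of $Z_\omega$ without the rows $T'$ and the columns $S'$, up to a sign that does not depend on $\omega$. In each non-zero term of this determinant, the off-diagonal entries of $Z_\omega$ that occur form an $(S',T')$-flow. Each flow arises exactly once.
\end{proof}

The next lemma says that a few points of a Grassmannian can be linearly dependent only if two of them are close.

\begin{lemma}\label{lem:grassmann}
Let $K_1,\dots,K_r$ be matrices of the same shape over a field, and let $a_1,\dots,a_r$ be scalars with $a_1\ne0$. Suppose that $\sum_i a_i\det K_i[S',T']=0$ for all sets $S'$ of rows and $T'$ of columns with $0\le|S'|=|T'|\le r-1$. Then $r\ge2$, and $\rk(K_1-K_j)\le r-2$ for some $j\ge2$.
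\end{lemma}

\begin{proof}
The empty minors give $\sum_i a_i=0$, so $r\ge2$. Suppose that $\rk(K_1-K_j)\ge r-1$ for all $j\ge2$. Then we can choose vectors $v_2,\dots,v_r$ one after another such that the vectors $(K_1-K_j)v_j$ are linearly independent. Let $P$ be a matrix with $r-1$ rows that maps these vectors, in order, to the standard basis. Let $V$ have the columns $v_j$, and let $R$ have the columns $PK_jv_j$.

By multilinearity and the Cauchy--Binet formula, $f(K)=\det(PKV-R)$ is a linear combination of the minors of $K$ of order at most $r-1$, including the empty one. Hence $\sum_i a_if(K_i)=0$. For $j\ge2$ the matrix $PK_jV-R$ has a zero column, while $PK_1V-R$ is the identity. So $a_1=0$, a contradiction.
\end{proof}

Our last tool combines two classical ideas. The derivatives of a matrix of maximum rank map its kernel into its image, as in Flanders' work on matrix spaces \cite{Flanders}, and disjoint paths are detected by minors \cite{Lindstrom}.

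\begin{lemma}\label{lem:hit}
Let $\omega$ and $\omega'$ be weightings of a network, and let $\rho=\rk(K_\omega-K_{\omega'})$. There is a set $X$ of at most $2\rho$ vertices such that every walk $R$ from $S$ to $T$ that avoids $X$ satisfies $\omega(R)=\omega'(R)$.
\end{lemma}

\begin{proof}
Write $G=G_\omega$, $G'=G_{\omega'}$ and $\Delta=K_\omega-K_{\omega'}$. Let $\mathcal L$ and $\mathcal R$ be the left and right kernels of $\Delta$ over $\F$. For each vertex $u$, define linear forms on $\mathcal L$ and on $\mathcal R$ by
\[
p_u(\xi)=\xi^{\mathsf T}G[S,u]\qquad\text{and}\qquad q_u(\eta)=G[u,T]\,\eta.
\]
Define $p'_u$ and $q'_u$ in the same way from $G'$.

Let $\partial$ be the derivative with respect to one of the variables, and let $\xi\in\mathcal L$ and $\eta\in\mathcal R$. Differentiating $\Delta\eta=0$ gives
\[
\xi^{\mathsf T}(\partial\Delta)\eta=-\xi^{\mathsf T}\Delta\,\partial\eta=0.
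\]
We have $\partial G=-G(\partial Z_\omega)G$, and similarly for $G'$. Taking the variables $y_u$ and $x_e$, we obtain for every vertex $u$ and every arc $e=uv$
\begin{equation}\label{eq:tensor}
p_u\otimes q_u=p'_u\otimes q'_u\qquad\text{and}\qquad\omega(e)\,p_u\otimes q_v=\omega'(e)\,p'_u\otimes q'_v.
\end{equation}

Let $V^-$ be the set of vertices $u$ with $p_u=0$. For $u\in V^-$, the column $G[S,u]$ is annihilated by $\mathcal L$ and so lies in the column space of $\Delta$. Thus $\rk G[S,V^-]\le\rho$.

Suppose there were $\rho+1$ disjoint paths from $S$ to $V^-$. Set all $y_v$ and the variables of the arcs on these paths to $1$, and all other variables to $0$. Then $Z_\omega$ remains invertible, and the submatrix of $G$ given by the starts and ends of the paths becomes a non-singular diagonal matrix. This contradicts the bound on the rank. By Menger's Theorem, a set $X^-$ of at most $\rho$ vertices meets all paths from $S$ to $V^-$. Symmetrically, a set $X^+$ of at most $\rho$ vertices meets all paths from $\{u: q_u=0\}$ to $T$. Put $X=X^-\cup X^+$.

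Let $R$ be a walk from $s\in S$ to $t\in T$ that avoids $X$. Every vertex $u$ of $R$ has $p_u\ne0$ and $q_u\ne0$. By the first identity in \eqref{eq:tensor}, there is $\lambda_u\in\F\setminus\{0\}$ with $p'_u=\lambda_up_u$ and $q'_u=\lambda_u^{-1}q_u$. By the second, every arc $e=uv$ of $R$ satisfies $\omega(e)/\omega'(e)=\lambda_u/\lambda_v$. Hence $\omega(R)/\omega'(R)=\lambda_s/\lambda_t$.

As $s$ has in-degree zero, column $s$ of both $G$ and $G'$ is $1/y_s$ times the unit vector at $s$. So $p_s=p'_s$ and $\lambda_s=1$. Likewise $q_t=q'_t$ and $\lambda_t=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With $h$ as in Theorem~\ref{thm:grid}, put
\[
L=45m^3+2,\qquad w=mL^m,\qquad\kappa(m)=m\kappa'+h(w).
\]
Suppose that \eqref{eq:relation} holds with $c_1\ne0$, and that $\tau_{ij}(D)>\kappa(m)$ for all $i\ne j$. Let $\beta$ be the haven of order $h(w)$ from Lemma~\ref{lem:haven}. Let $W$ be the wall that Theorem~\ref{thm:grid} provides for $\beta$, and let $W^*$ be the slice from Lemma~\ref{lem:homogeneous}.

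Set aside the first and the last of the $L$ slices into which $W^*$ is divided. Group the others into consecutive triples, and call the slices they span \emph{units}. Group the units into consecutive $m$-tuples, and call the slices they span \emph{blocks}. There are $15m^2$ blocks, and they are pairwise disjoint. Every horizontal path enters and leaves every block by an arc of $W^*$, and these are the only arcs of $W^*$ with exactly one end in the block.

Let $\mathcal C$ be the class of $W^*$ that contains $1$. For $i\in\mathcal C$, Observation~\ref{obs:potential} gives a function $\sigma_i\colon V(W^*)\to\C\setminus\{0\}$ with $\omega_i(uv)/\omega_1(uv)=\sigma_i(v)/\sigma_i(u)$ on the arcs of $W^*$. Extend $\sigma_i$ by $1$ to $V(D)$, and multiply $\omega_i(uv)$ by $\sigma_i(u)/\sigma_i(v)$ for every arc $uv$ of $D$. This does not change the weight of any cycle. We may therefore assume that
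\begin{equation}\label{eq:gauge}
\omega_i(e)=\omega_1(e)\qquad\text{for all $i\in\mathcal C$ and $e\in E(W^*)$.}
\end{equation}

For a block $A$ we define a network $D_A$. Start with $D-V(A)$. For each horizontal path $P$, restore the arc by which $P$ leaves $A$, giving it a new tail $s_P$, and the arc by which $P$ enters $A$, giving it a new head $t_P$. These arcs keep their weights. Let $S$ consist of the vertices $s_P$ and $T$ of the vertices $t_P$.

\begin{claim}\label{claim:class}
Every $(S',T')$-flow $O$ of $D_A$ with $|S'|\le m$ satisfies $\sum_{i\in\mathcal C}c_i\,\omega_i(O)=0$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:class}.}
Let $I=\{P: t_P\in T'\}$ and $J=\{P: s_P\in S'\}$. The union of $O$ with any $(I,J)$-filling of $A$ is a packing in $D$. Apply Observation~\ref{obs:concat} to the division of $A$ into its units $U_1,\dots,U_m$, with any carrier, to obtain states $(I_u,J_u)$.

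Let $u\in[m]\setminus\mathcal C$. The middle slice of $U_u$ has the same classes as $W^*$, so it contains a cycle separating $1$ and $u$. Lemma~\ref{lem:switch} gives $(I_u,J_u)$-fillings $F_u$ and $F_u'$ of $U_u$ with
\[
z_u:=\omega_u(F'_u)/\omega_u(F_u)\ne\omega_1(F'_u)/\omega_1(F_u).
\]
For each $u\in\mathcal C$, fix one $(I_u,J_u)$-filling of $U_u$ by Lemma~\ref{lem:route}. Let $F_0$ consist of these fixed fillings and the segments of the carrier between the units.

Every choice between $F_u$ and $F'_u$, for all $u\notin\mathcal C$, completes $O\cup F_0$ to a packing. A linear combination of the resulting instances of \eqref{eq:relation} reads
\[
\sum_{i=1}^m c_i\,\omega_i(O)\cdot\omega_i(F_0)\prod_{u\notin\mathcal C}\bigl(\omega_i(F'_u)-z_u\,\omega_i(F_u)\bigr)=0.
\]
For $i\notin\mathcal C$, the factor with $u=i$ vanishes. For $i\in\mathcal C$, the expression that multiplies $c_i\,\omega_i(O)$ is independent of $i$ by \eqref{eq:gauge}, and it is non-zero by the choice of the $z_u$. \hfill$\blacksquare$

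\medskip
An \emph{excursion} from a block $A$ is a walk in $D$ that starts with an arc of $W^*$ leaving $A$, ends with an arc of $W^*$ entering $A$, and has no internal vertex in $A$.

\begin{claim}\label{claim:excursion}
For every block $A$ there are $j_A\in\mathcal C\setminus\{1\}$ and $X_A\subseteq V(D)\setminus V(A)$ with $|X_A|\le2m$ such that $\omega_1$ and $\omega_{j_A}$ agree on every excursion from $A$ that avoids $X_A$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:excursion}.}
In the network $D_A$, put $a_i=c_i\det Z_{\omega_i}$, so that $a_1\ne0$. By Claim~\ref{claim:class} and Lemma~\ref{lem:expand},
\[
\sum_{i\in\mathcal C}a_i\det K_{\omega_i}[S',T']=0\qquad\text{whenever }|S'|=|T'|\le m.
\]
Lemma~\ref{lem:grassmann} gives $j_A\in\mathcal C\setminus\{1\}$ with $\rk(K_{\omega_1}-K_{\omega_{j_A}})\le m-2$. Take the set provided by Lemma~\ref{lem:hit}, and replace each of its members in $S\cup T$ by the unique neighbour of that vertex in $D_A$. Since the excursions from $A$ are exactly the walks from $S$ to $T$ in $D_A$, the resulting set $X_A$ is as required. \hfill$\blacksquare$

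\medskip
At least $15m$ blocks share the same index $j=j_A$. Join two of them, $A$ and $A'$, if $X_A$ meets $A'$ or $X_{A'}$ meets $A$. Every subgraph of the resulting graph has average degree at most $4m$, so the graph is $(4m+1)$-colourable. As $15m\ge3(4m+1)$, there are three pairwise non-adjacent blocks $A_1,A_2,A_3$ among them. The set
\[
X=X_{A_1}\cup X_{A_2}\cup X_{A_3}
\]
is disjoint from all three blocks, and $|X|\le6m<w$.

The set $X$ misses a rightward and a leftward path, so $A_1$, $A_2$ and $A_3$ lie in a common strong component $W'$ of $W^*-X$. By the remark after Theorem~\ref{thm:grid}, we have $W'\subseteq\beta(X)$. By Lemma~\ref{lem:haven}, $\beta(X)$ also contains a cycle $C$ separating $1$ and $j$.

Take a closed walk in $\beta(X)$ that starts in $W'$ and visits $C$. If $\omega_1$ and $\omega_j$ agree on it, insert one turn around $C$. We obtain a closed walk on which the two weightings disagree. Cut it at all its visits to $V(W')$. One of the pieces is a walk $R$ in $D-X$ with both ends in $W'$, with no internal vertex in $W'$, and with $\omega_1(R)\ne\omega_j(R)$.

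The two ends of $R$ miss one of the three blocks, say $A_1$, and so $R$ is disjoint from $A_1$. Extend $R$ by a shortest path in $W'$ from $A_1$ to its first vertex, and by a shortest path in $W'$ from its last vertex to $A_1$. The result is an excursion from $A_1$ that avoids $X$. By \eqref{eq:gauge}, the weightings $\omega_1$ and $\omega_j$ still disagree on it. This contradicts Claim~\ref{claim:excursion} and completes the induction.
\end{proof}

We have made no attempt to optimise $\kappa$. It enters the exponent of the number of oracle calls, so Corollary~\ref{cor:NC} is a statement about each fixed group and does not settle \textsc{Exact Matching}. The reduction also uses bipartiteness in an essential way, and it does not handle edge costs. It would be interesting to know whether $\kappa(m)$ can be taken linear in $m$, and whether Theorem~\ref{thm:reduction} has an analogue for general graphs.

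\end{document}
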